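\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{axiom}[thm]{Axiom}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Af}{\mathscr{A}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Mb}{\boldsymbol{M}}
\newcommand{\Nb}{\boldsymbol{N}}
\newcommand{\Lb}{\boldsymbol{L}}
\newcommand{\Ib}{\boldsymbol{I}}
\newcommand{\xb}{\boldsymbol{x}}
\newcommand{\pb}{\boldsymbol{p}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\kin}{\mathrm{kin}}
\newcommand{\wot}{\mathbin{\overline{\otimes}}}

\title{On the split property in theories with a stress-energy tensor}
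\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The split property is usually derived from a nuclearity condition, and it implies that translations have local generators. A converse is proved for locally covariant quantum field theories in three or more spacetime dimensions, without any phase space condition, mass gap or conformal symmetry. Suppose that the theory has a stress-energy tensor in Minkowski space, obeying a mild infrared bound. Then, in every spacetime, the von Neumann algebras of separated bounded parts of a Cauchy surface generate a tensor product, provided that each part can be embedded in Euclidean space. If Haag duality holds for one diamond in one spherical universe, then strict inclusions of diamonds are split in all spacetimes. The proof combines an estimate for two distant double cones with a rigidity argument that unlinks regions and turns them inside out.
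\end{abstract}

\section{Introduction}

\begin{quotation}
\noindent\emph{Without such an assumption of the mutually independent existence \dots\ of spatially distant things \dots\ physical thought in the sense familiar to us would not be possible.}\\
A.~Einstein, in~\cite{Einstein}.
\end{quotation}

Experimenters in separate laboratories expect to be able to prepare their systems independently. In quantum field theory, commutativity at spacelike separation does not guarantee this. One needs the local von Neumann algebras to generate a tensor product, so that normal product states exist. This property was conjectured by Borchers and proved for the free field by Buchholz~\cite{Buchholz}. Together with its companion, the existence of a type~I factor between the algebras of strictly nested regions, it is known as the \emph{split property}~\cite{DAntoniLongo,DoplicherLongo}. It does not follow from the Haag--Kastler axioms, as one sees by taking infinitely many free fields of equal mass. The general proofs therefore add a nuclearity condition, which limits the number of local degrees of freedom at given energy~\cite{BuchholzWichmann,BDF}.

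One of the best known consequences of the split property is the quantum Noether theorem of Buchholz, Doplicher and Longo~\cite{BDL}, according to which translations can be implemented by local operators. These play the part of integrals of a stress-energy tensor. It is natural to ask whether the implication can be reversed: does a theory with a stress-energy tensor have the split property? Morinelli, Tanimoto and Weiner~\cite{MTW} answered this for chiral conformal theories, by showing that every diffeomorphism covariant net on the circle is split. They also found a diffeomorphism covariant net on two-dimensional Minkowski space that is not. Their proof depends on the structure of the diffeomorphism group of the circle, and to our knowledge the question has remained open for general theories in higher dimensions.

In curved spacetimes, Verch established the split property for the Klein--Gordon field~\cite{Verch93}. Fewster showed that, in any locally covariant theory, it passes between spacetimes with diffeomorphic Cauchy surfaces, and used the same method to reduce splitting distances~\cite{FewsterSplit}. Modular nuclearity can be transported similarly~\cite{LechnerSanders}, and the split property leads to a tensor structure for the theory~\cite{BFIR}. Each of these model-independent results takes the split property or nuclearity as an input.

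Our purpose is to derive the split property instead. We consider locally covariant theories in dimension $n\ge3$ with the timeslice property and local quasi-equivalence. In Minkowski space we assume a vacuum and a stress-energy tensor, whose fluctuations obey an infrared bound that holds if there is a mass gap or if the tensor scales canonically at long distances. Theorem~\ref{thm:main} states that finitely many separated, bounded, connected parts of a Cauchy surface then generate a tensor product, provided that each can be embedded in $\RR^{n-1}$. They may be nested or linked, and arbitrarily close. The proviso is automatic in Minkowski, de~Sitter and Kruskal spacetimes, for example. Theorem~\ref{thm:split} produces intermediate type~I factors in all spacetimes, given a weak form of Haag duality in a single spherical universe. Along the way we obtain the Haag--Swieca compactness condition from the Minkowski assumptions alone.

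There are two ideas. The first is the rigidity argument that Fewster~\cite{FewsterSpin}, formalising reasoning of Verch~\cite{Verch01}, used to prove the spin-statistics connection. It cuts two regions out of their spacetime, deforms them, and embeds them in another, so that their original relative position is forgotten. We use this freedom to reduce every configuration to a pair of small double cones in Minkowski space, as far apart as we please. The second idea deals with that pair. We use the stress-energy tensor to carry one double cone off to infinity, and show that the joint state changes by a small total amount \emph{in norm}. After recalling the framework, we develop these ideas in turn and then combine them.

\section{Locally covariant theories}

Throughout, $n\ge3$ and $d=n-1$. We work in the framework of Brunetti, Fredenhagen and Verch~\cite{BFV}. The objects of $\Loc$ will be the \emph{connected}, oriented and time-oriented globally hyperbolic spacetimes of dimension $n$. Its morphisms are the isometric embeddings that preserve both orientations and have causally convex image. A theory is a functor $\Af$ from $\Loc$ to the category of unital $C^*$-algebras and injective unital $*$-homomorphisms.

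By a \emph{region} of $\Mb$ we mean a nonempty, connected, open, causally convex subset. Every compact set lies in a relatively compact region. A region $O$ is itself a spacetime, and the image of its algebra in $\Af(\Mb)$ is denoted $\Af^\kin(\Mb;O)$. These algebras increase with $O$, and obey $\Af(\psi)\Af^\kin(\Mb;O)=\Af^\kin(\Nb;\psi(O))$ for every $\psi:\Mb\to\Nb$. We make two standard assumptions.

\begin{axiom}[Timeslice]\label{ax:time}
If the image of $\psi:\Mb\to\Nb$ contains a Cauchy surface of $\Nb$, then $\Af(\psi)$ is an isomorphism.
\end{axiom}

\begin{axiom}[Local quasi-equivalence]\label{ax:lqe}
Each $\Af(\Mb)$ has a distinguished nonempty class of nonzero unital representations, called admissible. If $\psi:\Mb\to\Nb$ is a morphism and $\pi,\pi'$ are admissible for $\Mb,\Nb$, then $\pi$ and $\pi'\circ\Af(\psi)$ are quasi-equivalent on $\Af^\kin(\Mb;O)$ for every relatively compact region $O$ of $\Mb$.
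\end{axiom}

The GNS representations of a locally quasi-equivalent state space~\cite{BFV} satisfy Axiom~\ref{ax:lqe}. Indeed, such a state space is stable under pull-backs and under the operations $\omega\mapsto\omega(B^*\cdot B)/\omega(B^*B)$, so $\pi'\circ\Af(\psi)$ has a dense set of vectors that generate admissible subrepresentations. The massive Klein--Gordon field is the basic example~\cite{Verch94,BFV}.

The restriction to connected spacetimes is deliberate. Were we to impose Axiom~\ref{ax:lqe} on disjoint unions as well, and to admit product representations there, we would be assuming what we wish to prove.

From now on, Cauchy surfaces are smooth and spacelike, and carry the induced orientation. A \emph{domain} is a nonempty connected open subset of a Cauchy surface, and $S\Subset V$ means that the closure of $S$ is compact and contained in $V$. The Cauchy development $D_{\Mb}(S)$ of a domain is a region with Cauchy surface $S$. Given an admissible representation $\pi$, we write
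\[
\Af_{\Mb}(S)=\Af^\kin(\Mb;D_{\Mb}(S)),\qquad \Rc_{\Mb}(S)=\pi(\Af_{\Mb}(S))''.
\]

\begin{definition}
Von Neumann algebras $\Rc_1,\dots,\Rc_m$ on a common Hilbert space are \emph{independent} if they commute with one another and $A_1\otimes\dots\otimes A_m\mapsto A_1\cdots A_m$ extends to an isomorphism of $\Rc_1\wot\cdots\wot\Rc_m$ onto $\Rc_1\vee\dots\vee\Rc_m$. An inclusion $\Rc_1\subset\Rc_2$ is \emph{split} if there is a type~I factor $\Fc$ with $\Rc_1\subset\Fc\subset\Rc_2$.
\end{definition}

Arbitrary normal states on independent algebras extend to a normal product state. Independence passes to von Neumann subalgebras, and is preserved by isomorphisms of any von Neumann algebra containing all the $\Rc_i$.

\section{Rigidity and relative position}\label{sec:rigidity}

In~\cite[Sect.~3]{FewsterSpin}, a property of pairs of regions is called rigid if it is stable under Cauchy development, under morphisms, and under shrinking the regions. Such a property can be passed along a chain of deformations. Independence does not quite fit this scheme, because Axiom~\ref{ax:lqe} controls weak closures only on relatively compact parts of a connected spacetime. We must therefore leave a margin around our regions and keep them joined together. The appropriate rules are as follows.

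\begin{lem}\label{lem:rules}
Assume Axioms~\ref{ax:time} and~\ref{ax:lqe}, and let $S$ be a domain in $\Mb$.
\begin{description}
\item[R1] $\Af_{\Mb}(S)\subset\Af^\kin(\Mb;O)$ for every region $O\supset S$. In particular, $\Af_{\Mb}(S)\subset\Af_{\Mb}(\widetilde S)$ for every domain $\widetilde S$ with $S\subset D_{\Mb}(\widetilde S)$.
\item[R2] If $\psi:\Mb\to\Nb$ is a morphism and $\psi(S)$ is a domain in $\Nb$, then $\Af(\psi)\Af_{\Mb}(S)=\Af_{\Nb}(\psi(S))$.
\item[R3] If, in addition, $S$ is relatively compact in $\Mb$, then $\Af(\psi)$ induces an isomorphism of $\Rc_{\Mb}(S)$ onto $\Rc_{\Nb}(\psi(S))$.
\end{description}
\end{lem}

\begin{proof}
The component of $O\cap D_{\Mb}(S)$ containing $S$ is a region that contains a Cauchy surface of $D_{\Mb}(S)$. Its algebra is therefore $\Af_{\Mb}(S)$, which gives R1. The two inclusions in R2 follow by applying R1 in $\Nb$ to the region $\psi(D_{\Mb}(S))$, and in $\Mb$ to the component of $\psi^{-1}(D_{\Nb}(\psi(S)))$ containing $S$. For R3, use R1 with a relatively compact region $O\supset S$, followed by Axiom~\ref{ax:lqe}.
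\end{proof}

It is convenient to record the effect of a whole deformation chain as a single isomorphism. The construction goes back to Fulling, Narcowich and Wald~\cite{FNW}; control of localisation of this kind was used in~\cite{Verch93,FewsterSplit}.

\begin{prop}\label{prop:transport}
Assume Axioms~\ref{ax:time} and~\ref{ax:lqe}. Let $V,V'$ be domains in spacetimes $\Mb,\Mb'$ with admissible representations $\pi,\pi'$, and let $\iota:V\to V'$ be an orientation-preserving diffeomorphism. Fix finitely many domains $S_i\Subset V$ and $S'_j\Subset V'$. Then there is an isomorphism $\theta:\Af_{\Mb}(V)\to\Af_{\Mb'}(V')$ such that
\begin{enumerate}
\item[(a)] for every domain $S\Subset V$, $\theta$ induces an isomorphism of $\Rc_{\Mb}(S)$ onto $\pi'(\theta(\Af_{\Mb}(S)))''$, again denoted $\theta$;
\item[(b)] $\theta(\Rc_{\Mb}(S_i))\subset\Rc_{\Mb'}(S_j')$ if $\iota(S_i)\Subset S_j'$, and $\theta(\Rc_{\Mb}(S_i))\supset\Rc_{\Mb'}(S_j')$ if $S_j'\Subset\iota(S_i)$.
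\end{enumerate}
\end{prop}

\begin{proof}
Identify $V'$ with $V$ by means of $\iota$. By the theorem of Bernal and S\'anchez~\cite{BernalSanchez}, the spacetimes $D_{\Mb}(V)$ and $D_{\Mb'}(V')$ can be written as $\RR\times V$, with metrics $\beta^\pm(dt^2-k^\pm_t)$ respectively, so that every level set of $t$ is a Cauchy surface and $t=0$ is the given one. Here $\beta^\pm>0$ and the $k_t^\pm$ are Riemannian.

For $0<\tau<1/4$, choose a smooth $\chi:\RR\to[0,1]$ that vanishes for $t\le-\tau$ and equals $1$ for $t\ge-\tau/2$. Let $\Ib$ be $\RR\times V$ with the metric
\[
\beta\,\bigl(dt^2-\chi(t)\,k^+_{t-2\tau}-\chi(-t)\,k^-_{t+2\tau}\bigr),
\]
where $\beta$ is smooth, positive, and equal to $\beta^\pm(t\mp2\tau,\cdot)$ for $\pm t\ge\tau$. A causal curve of $\Ib$ is causal for the shifted $+$ metric while $t>-\tau/2$, and for the shifted $-$ metric while $t<\tau/2$. Hence $t$ cannot have a finite limit at either end of an inextendible causal curve, and all its level sets are Cauchy surfaces of $\Ib$.

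Writing $\Lb_\pm$ for the regions $\{\pm t>\tau\}$ of $\Ib$, we have morphisms
\begin{equation}\label{eq:chain}
\Mb\longleftarrow D_{\Mb}(V)\longleftarrow\Lb_+\longrightarrow\Ib\longleftarrow\Lb_-\longrightarrow D_{\Mb'}(V')\longrightarrow\Mb'.
\end{equation}
The images of the middle four contain Cauchy surfaces, so Axiom~\ref{ax:time} yields an isomorphism $\theta:\Af_{\Mb}(V)\to\Af_{\Mb'}(V')$. For a domain $S\Subset V$, put $S^\pm=\{\pm2\tau\}\times S$. By R2 and R3, the left half of the chain identifies the $C^*$- and von Neumann algebras of $S$ in $\Mb$ with those of $S^+$ in $\Ib$. The right half does the same for $S$ in $\Mb'$ and $S^-$ in $\Ib$.

The causal past of the closure of $S^+$ meets $t=-2\tau$ in a compact set. Thus $S^+\subset D_{\Ib}(\widetilde S^-)$ for some domain $\widetilde S\Subset V$, and (a) follows from R1.

For (b), suppose $S\Subset\widetilde S\Subset V$, and fix a Riemannian metric on $V$. While a causal curve of $\Ib$ has $|t|\le2\tau$ and lies over the closure of $\widetilde S$, its spatial speed is bounded independently of $\tau$. For small $\tau$, it therefore cannot travel from $S$ to the complement of $\widetilde S$ in time $4\tau$. So $S^\pm\subset D_{\Ib}(\widetilde S^\mp)$. Only finitely many pairs are involved, so one $\tau$ serves for all of them, and R1 completes the proof.
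\end{proof}

Note that $\iota$ need not extend to the ambient Cauchy surfaces. Consider a ball surrounded by a spherical shell, and joined to it by a thin rod. No diffeomorphism of $\RR^d$ brings the ball outside the shell. However, an inversion centred in the cavity, followed by a reflection, does so on a neighbourhood of the three pieces. The next lemma gives the general version of this manoeuvre. Let us call a compact subset of a $d$-manifold \emph{embeddable} if it has a neighbourhood that can be smoothly embedded in $\RR^d$.

\begin{lem}\label{lem:untangle}
Let $N_1,N_2$ be disjoint, compact, connected, embeddable submanifolds with boundary, of codimension zero, in an oriented $d$-manifold. Let $\gamma$ be an embedded arc from $\partial N_1$ to $\partial N_2$, transverse to both and otherwise disjoint from $N_1\cup N_2$. Let $B_1,B_2\subset\RR^d$ be open balls with disjoint closures. Then some connected open neighbourhood of $N_1\cup\gamma\cup N_2$ has an orientation-preserving embedding $\iota$ in $\RR^d$ with $\iota(N_i)\subset B_i$.
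\end{lem}

\begin{proof}
Embed a connected neighbourhood of $N_i$ in the sphere $\RR^d\cup\{\infty\}$. The adjacent end of $\gamma$ enters one component of the complement of the image of $N_i$. Send a point of that component to $\infty$ by a M\"obius transformation, shrink the neighbourhood, and apply a similarity, including a reflection if necessary. This gives an orientation-preserving embedding $\iota_i$ of a neighbourhood of $N_i$ into $B_i$.

As $d\ge2$, the complement of $\iota_1(N_1)\cup\iota_2(N_2)$ has a unique unbounded component, and the images of both ends of $\gamma$ enter it. There is therefore an embedded arc $s\mapsto c(s)$ that agrees with $\iota_i(\gamma(s))$ near the respective ends and whose interior lies in this component.

Take oriented tubular coordinates $(s,w)\in\RR\times\RR^{d-1}$ about $\gamma$. Choose linear maps $J(s):\RR^{d-1}\to\RR^d$, depending smoothly on $s$, so that $\det(\dot c(s),J(s))>0$ and $J(s)=\partial_w\iota_i(s,0)$ near the ends. This is possible because the positively oriented completions of a given nonzero vector form a connected set. Near the ends, the map $(s,w)\mapsto c(s)+J(s)w$ agrees with $\iota_i$ to first order along $\gamma$, and we patch it to $\iota_i$ there with a cutoff in $s$. The resulting map is injective on the compact set $N_1\cup\gamma\cup N_2$ and has positive Jacobian at each of its points. It is therefore an embedding on a neighbourhood of that set.
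\end{proof}

\section{Distant regions in Minkowski space}\label{sec:minkowski}

We now supply the one configuration from which the others will follow. This section concerns Minkowski space $\Mb_0$ alone. For a ball $B$ in the plane $t=0$ we abbreviate $\Rc_{\Mb_0}(B)$ to $\Rc(B)$, and $B_r(\xb)$ denotes the open ball of radius $r$ about $\xb$.

\begin{axiom}[Vacuum]\label{ax:vac}
There is an admissible representation of $\Af(\Mb_0)$, on a Hilbert space $\Hc$ of dimension greater than one, in which the translations are implemented by a strongly continuous unitary group $U$ with spectrum in the closed forward cone. The invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic for the algebra of every double cone. The algebras of causally disjoint double cones commute.
\end{axiom}

We write $\omega=\langle\Omega,\cdot\,\Omega\rangle$, $\alpha_x=\mathrm{Ad}\,U(x)$, and $H$ for the Hamiltonian. Standard consequences~\cite{Haag} are that $\Omega$ spans $\ker H$, that it is separating for the algebras of bounded regions, and that $\omega(\alpha_{\xb}(A)A')\to\omega(A)\omega(A')$ for local $A,A'$ as $|\xb|\to\infty$. We also need two results of Borchers~\cite{Borchers}.
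\begin{description}
\item[B1] Let $K$ be a semibounded self-adjoint operator and let $P,Q$ be projections with $PQ=0$. If $P$ commutes with $e^{itK}Qe^{-itK}$ for all small $|t|$, then $Pe^{itK}Q=0$ for all real $t$.
\item[B2] Under Axiom~\ref{ax:vac}, every nonzero projection in $\Rc(B)$ is equivalent to the identity in $\Rc(\widetilde B)$ whenever $B\Subset\widetilde B$. In particular, each $\Rc(\widetilde B)$ is properly infinite.
\end{description}

Very little is required of the stress-energy tensor $T$. Fix a spatial unit vector $e$. We use only the vectors $\Theta(f)$ obtained by applying the momentum density along $e$, smeared with $f$, to the vacuum.

\begin{axiom}[Stress-energy]\label{ax:stress}
There is a continuous linear map $\Theta:C_0^\infty(\RR^n)\to\Hc$, with $U(x)\Theta(f)=\Theta(f(\cdot-x))$, having the following properties.
\begin{enumerate}
\item[(a)] Let $B,B'$ be balls and let $f(t,\xb)=a(t)b(\xb)$ be a real test function, with $\int a=1$ and $a$ supported in $[-\tau,\tau]$. Suppose that $b=1$ near the closed $\tau$-neighbourhood of $B$, and $b=0$ near that of $B'$. Then, for $A\in\Rc(B)$, $A'\in\Rc(B')$ and $X=AA'$,
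\begin{equation}\label{eq:ward}
\frac{d}{ds}\,\omega(\alpha_{se}(A)A')\Big|_{s=0}=i\langle\Theta(f),X\Omega\rangle-i\langle X^*\Omega,\Theta(f)\rangle .
\end{equation}
\item[(b)] Let $\nu$ be the tempered measure, given by the Bochner--Schwartz theorem, for which $|\hat f|^2d\nu$ is the energy-momentum distribution of $\Theta(f)$. There are constants $C,\delta>0$ such that
\begin{equation}\label{eq:IR}
\nu(\{p^0\le E\})\le C E^{\,n+2+2\delta}\qquad(0<E\le1).
\end{equation}
\end{enumerate}
\end{axiom}

Part (a) is the vacuum expectation value of the usual requirement that the smeared momentum density should generate translations on $\Rc(B)$ and commute with $\Rc(B')$; compare~\cite[Sect.~2.1]{Verch00}. It is enough to have it for smooth operators, since one may integrate in $s$ and pass to limits. No self-adjointness, energy bounds or higher correlation functions of $T$ are involved.

Part (b) restricts only the behaviour at long distances. Once the vacuum expectation value of $T$ is subtracted, it holds for every $\delta$ if there is a mass gap. Canonical scaling at low energies gives the exponent $2n$, that is, $\delta=(n-2)/2$. For comparison, the K\"all\'en--Lehmann representation of a conserved symmetric tensor already gives \eqref{eq:IR} with $\delta=0$. Massive and massless free scalar fields satisfy both axioms of this section.

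Suppose that two double cones are a distance $L$ apart. We may then move one of them using a test function spread over a scale $L$ in both space and time, a device familiar from Requardt's treatment of charges~\cite{Requardt}. With canonical scaling, $\Theta(f)$ has norm of order $1/L$, which just fails to be integrable. The necessary improvement comes from the fact that $\Theta(f)$ has low energy, whereas an operator that commutes with most of its translates creates very little at low energy. The following lemma is a variant of an argument of Araki, Hepp and Ruelle~\cite{AHR}. What matters for us is that the bound involves the volume of $Z$ and not its diameter.

\begin{lem}\label{lem:low}
Assume Axiom~\ref{ax:vac}. Let $X$ be a bounded self-adjoint operator that commutes with $\alpha_{(t,\xb)}(X)$ whenever $|t|\le1$ and $\xb\notin Z$, where $Z\subset\RR^d$ has finite volume $|Z|$. Then
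\[
\|\mathbf 1_{(E/2,E]}(H)X\Omega\|^2\le 12\,|Z|\,E^{\,n-2}\,\|X\Omega\|^2\qquad(0<E\le1).
\]
\end{lem}

\begin{proof}
Let $\mu$ be the energy-momentum distribution of $X\Omega$. The function
\[
\frac1{2i}\,\omega([X,\alpha_{(t,\xb)}(X)])=\int\sin(p^0t-\pb\cdot\xb)\,d\mu(p)
\]
is bounded by $\|X\Omega\|^2$, and vanishes for $|t|\le1$, $\xb\notin Z$. Integrate it over $\xb$ against $(2\pi)^{-d/2}E^de^{-E^2|\xb|^2/2}$, and over $0\le t\le1$ against $1-t$. This gives
\[
\int\frac{p^0-\sin p^0}{(p^0)^2}\;e^{-|\pb|^2/(2E^2)}\,d\mu(p)\le\tfrac12E^d\,|Z|\,\|X\Omega\|^2 .
\]
The integrand is nonnegative on the forward cone. For $E/2<p^0\le E\le1$, its first factor is at least $p^0/7\ge E/14$, and its second is at least $e^{-1/2}$ because $|\pb|\le p^0$. The result follows, as $7e^{1/2}<12$.
\end{proof}

Fix $r>0$, and let $\mathcal C_r$ be the maximal $C^*$-tensor product of two copies of $\Rc(B_r(0))$. For $L>2r$, locality provides a representation $\sigma_L$ of $\mathcal C_r$ on $\Hc$ with
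\[
\sigma_L(A\otimes A')=\alpha_{Le}(A)A'.
\]
There is also the tensor product representation $\sigma_\infty$ on $\Hc\otimes\Hc$. Let $\varphi_L$ and $\varphi_\infty$ be the states of $\mathcal C_r$ induced in these representations by $\Omega$ and $\Omega\otimes\Omega$. Clustering says that $\varphi_L\to\varphi_\infty$ pointwise. The stress-energy tensor gives much more.

\begin{prop}\label{prop:norm}
Under Axioms~\ref{ax:vac} and~\ref{ax:stress}, $\|\varphi_L-\varphi_\infty\|=O(L^{-\delta})$ as $L\to\infty$.
\end{prop}

\begin{proof}
Choose real test functions $a$ and $b$ such that $\int a=1$, $a$ is supported in $[-1/8,1/8]$, $b=1$ for $|\xb|\le1/4$ and $b=0$ for $|\xb|\ge1/2$. For $L\ge\max(1,16r)$, the function
\[
f_L(t,\xb)=L^{-1}a(t/L)\,b(\xb/L-e)
\]
meets the conditions of Axiom~\ref{ax:stress}(a) for $B=B_r(Le)$, $B'=B_r(0)$ and $\tau=L/8$. Let $X$ be a self-adjoint element of the algebraic tensor product, of norm at most one in $\mathcal C_r$, and put $X_L=\sigma_L(X)$. By \eqref{eq:ward} and linearity,
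\begin{equation}\label{eq:deriv}
\Bigl|\frac{d}{dL}\varphi_L(X)\Bigr|\le2\,|\langle\Theta(f_L),X_L\Omega\rangle| .
\end{equation}

In what follows, constants are independent of both $X$ and $L$. We have $\|X_L\|\le1$, and $X_L$ satisfies the hypothesis of Lemma~\ref{lem:low} with $Z$ the union of the closed balls of radius $2r+1$ about $0$ and $\pm Le$. The volume of $Z$ is bounded independently of $L$. Moreover, for each $N$ we have $|\hat f_L(p)|\le C_NL^{n-1}(1+Lp^0)^{-N}$ on the forward cone. Writing $E_k=2^{-k}$ and $P_k=\mathbf 1_{(E_k/2,E_k]}(H)$ for $k\ge0$, Lemma~\ref{lem:low} and \eqref{eq:IR} give
\[
\|P_kX_L\Omega\|\le C E_k^{\,n/2-1},\qquad
\|P_k\Theta(f_L)\|\le C L^{n-1}(1+LE_k)^{-N}E_k^{\,n/2+1+\delta}.
\]
The vector $\Theta(f_L)$ has no component at zero energy, by \eqref{eq:IR}. Its component at energies above $1$ decays faster than any power of $L$, because $\nu$ is tempered. Taking $N>n+\delta$, we find
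\[
|\langle\Theta(f_L),X_L\Omega\rangle|\le CL^{-1-\delta}\Bigl(1+\sum_{k\ge0}\frac{(LE_k)^{n+\delta}}{(1+LE_k)^{N}}\Bigr)\le C'L^{-1-\delta}.
\]
Now integrate \eqref{eq:deriv} from $L$ to infinity, using clustering to identify the limit. This gives $|\varphi_L(X)-\varphi_\infty(X)|\le 2C'L^{-\delta}/\delta$. The elements $X$ considered are dense in the self-adjoint part of the unit ball of $\mathcal C_r$, so the result follows.
\end{proof}

An approximate product state turns out to be enough, because positivity of the energy enforces a zero-one law. The use of Borchers' results to strengthen a statement about product states follows~\cite{Buchholz}.

\begin{thm}\label{thm:distant}
Assume Axioms~\ref{ax:vac} and~\ref{ax:stress}. For every $r>0$, the algebras $\Rc(B_r(Le))$ and $\Rc(B_r(0))$ are independent for all sufficiently large $L$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:norm} with radius $r+1$, and take $L$ so large that $\|\varphi_L-\varphi_\infty\|<2$. Vector states of disjoint representations are at distance $2$, so $\sigma_L$ and $\sigma_\infty$ are not disjoint. There are therefore nonzero projections $Q_L,Q_\infty$ in their respective commutants that define unitarily equivalent subrepresentations.

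Let $\Nc=\sigma_L(\mathcal C_{r+1})''$ and let $\Nc_0=\Rc(B_r(Le))\vee\Rc(B_r(0))$. We claim that the normal homomorphism $Y\mapsto YQ_L$ is injective on $\Nc_0$. It suffices to show that a projection $F\in\Nc_0$ with $FQ_L=0$ must vanish. Let $z\neq0$ be the central projection of $\Nc$ onto the closed span of $\Nc'Q_L\Hc$. Then $zF=0$. For $|t|<1$, the operator $e^{itH}Fe^{-itH}$ lies in $\Nc$, and so commutes with $z$. By B1, $ze^{itH}F=0$ for all $t$, and averaging over $t$ gives
\[
z\,|\Omega\rangle\langle\Omega|\,F=0.
\]
As $\Omega$ is separating for $\Nc$ and $z\ne0$, we conclude that $F=0$.

The same argument applies on $\Hc\otimes\Hc$, with Hamiltonian $H\otimes1+1\otimes H$ and vacuum $\Omega\otimes\Omega$. It shows that $Y\mapsto YQ_\infty$ is injective on $\Rc(B_r(0))\wot\Rc(B_r(0))$. Combining these two facts with the equivalence of the subrepresentations, we obtain an isomorphism of $\Rc(B_r(0))\wot\Rc(B_r(0))$ onto $\Nc_0$ that sends $A\otimes A'$ to $\alpha_{Le}(A)A'$.
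\end{proof}

Before returning to curved spacetimes, we note that this already implies the phase space condition of Haag and Swieca~\cite{HaagSwieca}. The corresponding implication for split inclusions is known from~\cite{BDAL}.

\begin{cor}\label{cor:HS}
Under Axioms~\ref{ax:vac} and~\ref{ax:stress}, the map $A\mapsto e^{-\beta H}A\Omega$ from $\Rc(B_r(0))$ to $\Hc$ is compact for all $r,\beta>0$.
\end{cor}

\begin{proof}
Let $(A_k)$ be a bounded sequence. Since $\Omega$ is separating, we may pass to a subsequence and subtract its limit, so that $A_k\to0$ $\sigma$-weakly. Choose $L$ as in Theorem~\ref{thm:distant} for radius $r+1$. A normal functional on a von Neumann tensor product is a norm limit of finite sums of products of normal functionals. Hence $\omega(A_k^*Y)\to0$ uniformly for $Y$ in the unit ball of $\Rc(B_{r+1}(Le))$. In particular,
\[
G_k(x)=\langle A_k\Omega,U(x)A_k\Omega\rangle\longrightarrow0
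\]
for all $x$ in an open neighbourhood $W\subset\RR^n$ of $Le$.

The $G_k$ extend to uniformly bounded analytic functions of time in the upper half-plane. Bounding $\log|G_k|$ by its Poisson integral shows that $G_k(t+2i\beta,\xb)\to0$ for $(t,\xb)\in W$. These functions are the Fourier transforms of the energy-momentum distributions $\mu_k$ of $e^{-\beta H}A_k\Omega$. By the spectrum condition, the $\mu_k$ have a uniformly bounded exponential moment. They are therefore tight, and any weak limit point has a real analytic Fourier transform that vanishes on $W$. Every limit point is thus zero, and $\|e^{-\beta H}A_k\Omega\|^2=\mu_k(\RR^n)\to0$.
\end{proof}

\section{The split property}

We can now combine the two preceding sections.

\begin{thm}\label{thm:main}
Let $\Af$ be a locally covariant theory in dimension $n\ge3$ obeying Axioms~\ref{ax:time}, \ref{ax:lqe}, \ref{ax:vac} and~\ref{ax:stress}. Let $S_1,\dots,S_m$ be domains in a Cauchy surface $\Sigma$ of any spacetime $\Mb$, whose closures are compact, embeddable and pairwise disjoint. Then $\Rc_{\Mb}(S_1),\dots,\Rc_{\Mb}(S_m)$ are independent in every admissible representation.
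\end{thm}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Enclose the closures of the $S_i$ in the interiors of pairwise disjoint, compact, connected, embeddable submanifolds $N_i\subset\Sigma$ with smooth boundary. As $\Sigma$ is connected, some component of the complement of their union adjoins two of them, say $N_1$ and $N_2$. Join these by an arc $\gamma$ through that component, as in Lemma~\ref{lem:untangle}.

By Theorem~\ref{thm:distant}, there are balls $B_1,B_2$ with disjoint closures, in the plane $t=0$ of $\Mb_0$, whose algebras are independent. Lemma~\ref{lem:untangle} gives a domain $V\supset N_1\cup\gamma\cup N_2$ and an orientation-preserving embedding $\iota$ of $V$ in that plane, with $\iota(N_i)\subset B_i$ for $i=1,2$. Choose domains $S_i'\Subset\iota(V)$ with $\iota(S_i)\Subset S_i'\subset B_i$. Choose also a domain $S\Subset V$ that contains $N_1\cup\gamma\cup N_2$ and whose closure misses $N_3,\dots,N_m$.

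Proposition~\ref{prop:transport} now provides an isomorphism $\theta$ of $\Rc_{\Mb}(S)$ onto a von Neumann algebra on $\Hc$, with
\[
\theta(\Rc_{\Mb}(S_i))\subset\Rc(B_i)\qquad(i=1,2).
\]
Hence $\Rc_{\Mb}(S_1)$ and $\Rc_{\Mb}(S_2)$ are independent subalgebras of $\Rc_{\Mb}(S)$. On the other hand, the closure of $S$ is embeddable by means of $\iota$, so the inductive hypothesis shows that $\Rc_{\Mb}(S),\Rc_{\Mb}(S_3),\dots,\Rc_{\Mb}(S_m)$ are independent. Associativity of the tensor product completes the proof.
\end{proof}

If $\Sigma$ is diffeomorphic to an open subset of the $d$-sphere, or to the sphere itself, all its proper compact subsets are embeddable. For $m\ge2$ the theorem then places no restriction on the shapes of the domains. In particular, a double cone in Minkowski space is independent of every bounded shell that surrounds it at a positive distance.

To obtain a split inclusion, we need a local algebra whose commutant is also local. This is the content of Haag duality in a closed universe. It suffices to have a single, much weakened, instance.

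\begin{axiom}[Weak duality]\label{ax:dual}
There is a spacetime $\Mb_*$ with a Cauchy surface $\Sigma_*$ diffeomorphic to the standard $d$-sphere, and there are domains $G,\widetilde G\subset\Sigma_*$, neither of them dense, such that
\[
\Rc_{\Mb_*}(G)'\subset\Rc_{\Mb_*}(\widetilde G)
\]
in some admissible representation on a separable Hilbert space.
\end{axiom}

For instance, Haag duality for complementary hemispheres of the Einstein static universe would do, as would wedge duality in de~Sitter space. For the Klein--Gordon field, see~\cite{Verch93}.

\begin{thm}\label{thm:split}
Suppose that the theory of Theorem~\ref{thm:main} also obeys Axiom~\ref{ax:dual}. Let $S_1\Subset S_2$ be domains in any spacetime $\Mb$, with $S_2$ diffeomorphic to $\RR^d$. Then the inclusion $\Rc_{\Mb}(S_1)\subset\Rc_{\Mb}(S_2)$ is split in every admissible representation. In particular, the vacuum net in Minkowski space has the split property for all strict inclusions of double cones.
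\end{thm}

\begin{proof}
We first find one split inclusion in $\Mb_*$. Write $\Rc_*$ and $\Hc_*$ for the algebras and Hilbert space of Axiom~\ref{ax:dual}. Choose a point $q\in\Sigma_*$ outside the closure of $\widetilde G$. Choose small coordinate balls $C_1,C_2\subset\Sigma_*$ whose closures are disjoint from each other, from $q$, and from the closure of $G$. By Theorem~\ref{thm:main}, the algebras $\Rc_*(C_1)$, $\Rc_*(C_2)$ and $\Rc_*(G)$ are independent.

Apply Proposition~\ref{prop:transport} to a diffeomorphism of $C_2$ onto the plane $t=0$ of $\Mb_0$. It shows that $\Rc_*(C_2)$ contains a unital copy of some $\Rc(B)$, which is properly infinite by B2. The commutant of $\Rc_*(C_1)\vee\Rc_*(G)$ contains $\Rc_*(C_2)$, and so is properly infinite too. Thus
\[
A\otimes A'\mapsto AA'\quad\text{on }\Hc_*,\qquad A\otimes A'\mapsto A\otimes A'\otimes1\quad\text{on }\Hc_*\otimes\Hc_*\otimes\ell^2
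\]
are faithful normal representations of $\Rc_*(C_1)\wot\Rc_*(G)$, on separable spaces and with properly infinite commutants. Any two such representations are unitarily equivalent~\cite[Sect.~V.3]{Takesaki}. Pulling back $\mathcal B(\Hc_*)\otimes1\otimes1$ by the equivalence gives a type~I factor $\Fc$ with
\[
\Rc_*(C_1)\subset\Fc\subset\Rc_*(G)'\subset\Rc_*(\widetilde G).
\]

Now $S_2$ and $\Sigma_*\setminus\{q\}$ are both diffeomorphic to $\RR^d$, and $S_1\Subset S_2$. So there is an orientation-preserving diffeomorphism $\iota:S_2\to\Sigma_*\setminus\{q\}$ with $\iota(S_1)\Subset C_1$. Choose a domain $S$ with $S_1\subset S\Subset S_2$ and $\widetilde G\Subset\iota(S)$. Proposition~\ref{prop:transport} gives an isomorphism $\theta$, defined on $\Rc_{\Mb}(S)$, such that
\[
\theta(\Rc_{\Mb}(S_1))\subset\Rc_*(C_1)\subset\Fc\subset\Rc_*(\widetilde G)\subset\theta(\Rc_{\Mb}(S)).
\]
Then $\theta^{-1}(\Fc)$ is a type~I factor between $\Rc_{\Mb}(S_1)$ and $\Rc_{\Mb}(S_2)$.

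For the last statement, write the larger double cone as $D_{\Mb_0}(S_2)$, with $S_2$ a ball in a spacelike hyperplane. Any compact subset of it lies in $D_{\Mb_0}(S_1)$ for a smaller concentric ball $S_1$.
\end{proof}

\section{Summary and Outlook}

The split property has usually been treated as an additional assumption on the size of a theory. We have seen that, for locally covariant theories in three or more dimensions, it can be traced to the existence of a stress-energy tensor. That tensor is used only to separate two distant double cones in Minkowski space. Rigidity then carries their independence to arbitrarily small separations, to nested and linked configurations, and to curved spacetimes, with no need for ground states or a spectrum condition there.

Both steps use $n\ge3$. In two dimensions, canonical scaling gives exactly $\delta=0$ in \eqref{eq:IR}, Lemma~\ref{lem:low} gives no gain, and the complement of a bounded interval is disconnected. This is consistent with the two-dimensional counterexample of~\cite{MTW}.

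Some questions remain. We do not know whether the infrared bound can be relaxed to $\delta=0$ when $n\ge3$. Theorem~\ref{thm:main} says nothing about domains that cannot be embedded in Euclidean space, since these cannot be brought into Minkowski space. Nor have we shown that Axiom~\ref{ax:dual} can be replaced by Haag duality in Minkowski space: the exterior of a double cone is unbounded, and so lies beyond the reach of Axiom~\ref{ax:lqe}. Finally, Corollary~\ref{cor:HS} is only qualitative. It would be interesting to know whether the fluctuations of the stress-energy tensor also control the nuclearity index.

\end{document}
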